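\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Appell polynomials and zeros of derivatives of the Riemann $\xi$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

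\begin{abstract}
Conrey proved in 1983 that all but a proportion $O(k^{-2})$ of the zeros of the $k$-th derivative of the Riemann $\xi$-function lie on the critical line. We prove unconditionally that the decay is exponential. The proportion of zeros up to height $T$ which are off the line or multiple is $O(e^{-(4-\eps)k})$, uniformly for $k\le\frac14\log T$. The exponent $4$ matches the density hypothesis, although no zero-density estimate is used.

Our approach reads a high derivative as an Appell polynomial and applies the saddle point idea of Campbell and Jalowy, with a short sum over primes in the role of the $R$-transform. It also shows that the $k$-th derivative is locally a cosine outside an exponentially small set of heights, and that the normalized gaps between its zeros have Gaussian fluctuations of variance $1/(8k^2)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Riemann $\xi$-function and its derivatives}
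Let
\[
\xi(s)=H(s)\zeta(s),\qquad H(s)=\tfrac12s(s-1)\pi^{-s/2}\Gamma(s/2),\qquad \Xi(t)=\xi(\tfrac12+it).
\]
The function $\xi$ is entire of order one and satisfies $\xi(s)=\xi(1-s)$. Let $N_k(T)$ count the zeros of $\xi^{(k)}$ with $0<\Im s\le T$, and let $E_k(T)$ count those among them which are multiple or lie off the critical line $\Re s=\frac12$. Both counts include multiplicity. The proportion of simple critical zeros is
\[
\alpha_k=1-\limsup_{T\to\infty}\frac{E_k(T)}{N_k(T)}.
\]
The Riemann Hypothesis would place all zeros of all derivatives on the critical line. Without it, the following is known.

\begin{proposition}[Conrey \cite{Co1,Co2}]\label{prop:Conrey}
As $k\to\infty$, we have $\alpha_k=1-O(k^{-2})$.
\end{proposition}

Rezvyakova \cite{Re1} showed that the proportion of zeros off the line is less than $\frac35k^{-2}$, and treated simple zeros in \cite{Re2}. To our knowledge, the order $k^{-2}$ has not been improved.

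\begin{question}\label{q:main}
Does $\alpha_k$ tend to $1$ exponentially fast?
\end{question}

\subsection{Appell polynomials and the $R$-transform}
The \emph{Appell polynomials} of a function $f$, holomorphic near $0$, are
\begin{equation}\label{eq:Appell}
A_{k,f}(z)=f(\partial_z)z^k=\partial_w^k\big[e^{zw}f(w)\big]_{w=0}=\frac{k!}{2\pi i}\oint e^{zw}f(w)\frac{\dd w}{w^{k+1}}.
\end{equation}
In the variable $w=ku$, the saddle points of this integral solve
\begin{equation}\label{eq:saddle}
\frac1u+R(u)=z,\qquad R(u)=-\frac{f'(ku)}{f(ku)}.
\end{equation}
Campbell and Jalowy \cite{CJ} use the fact that, for Laguerre--P\'olya functions $f$, this is the equation linking an $R$-transform to a Cauchy transform in free probability. One distinguished solution, far from the zeros of $f$, governs the integral. This persists when the zeros of $f$ are only close to the real line.

We carry this idea over to $\zeta$ at large height, where the position of the zeros is unknown, and answer Question~\ref{q:main} affirmatively.

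\subsection{Summary of the results}
\begin{itemize}
\item We prove $\alpha_k=1-O(e^{-(4-\eps)k})$, in a form which lets $k$ grow up to $\frac14\log T$ (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}).
\item Outside a set of heights of relative measure $O(e^{-(4-\eps)k})$, the function $\Xi^{(k)}$ is close to a cosine on the scale of its zero spacing (Theorem~\ref{thm:cosine}).
\item The typical deviation from equal spacing has exact order $1/k$ and is Gaussian (Theorem~\ref{thm:clt}).
\item Apart from the approximate functional equation, the only arithmetic inputs are Mertens' estimates and the mean value theorem for Dirichlet polynomials.
\end{itemize}

Section~\ref{sec:results} contains the statements and a sketch of the argument. Section~\ref{sec:background} reviews earlier work and the results we quote. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and the spacing results in Section~\ref{sec:spacing}. The appendix counts the zeros of $\xi^{(k)}$ uniformly in $k$.

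\subsection{Notation}
Given a height $T$, we put
\[
\ell=\tfrac12\log T,\qquad x_n=\frac{\log n}{\ell},\qquad \omega(x)=\frac{x}{1-x/2}\quad(0\le x<2).
\]
Thus $n\le T$ means $x_n\le2$. The letter $p$ denotes a prime, and $\Lambda$ is the von Mangoldt function. We write $a\ll b$ for $a=O(b)$, and $a\asymp b$ for $a\ll b\ll a$.

A \emph{test function} is a smooth $g\colon[0,\infty)\to\C$ which vanishes on $[2,\infty)$. We set $|g|_b=\max_{0\le j\le b}\sup|g^{(j)}|$. For a Dirichlet series $P(s)=\sum a_nn^{-s}$, we define the Dirichlet polynomial
\[
P[g](s)=\sum_n a_n\,g(x_n)\,n^{-s}.
\]
We say that $P$ is \emph{supported in} an interval $I$ if $a_n=0$ whenever $x_n\notin I$.

\section{Main results}\label{sec:results}
All results below are unconditional.

\subsection{Results for zeros on the critical line}
\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C_\eps$ such that, for all $T\ge2$ and all integers $0\le k\le\frac14\log T$,
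\[
E_k(T)\le C_\eps\,e^{-(4-\eps)k}\,T\log T.
\]
\end{theorem}

For fixed $k$ we have $N_k(T)\sim\frac{T}{2\pi}\log T$ by Lemma~\ref{lem:count}. The cases of fixed $k$ and of $k\asymp\log T$ therefore read as follows.

\begin{corollary}\label{cor:main}
Let $\eps>0$.
\begin{enumerate}
\item For every $k\ge0$, we have $\alpha_k\ge1-2\pi C_\eps e^{-(4-\eps)k}$.
\item If $0<c\le\frac14$ and $k=\lfloor c\log T\rfloor$, then all but $O_\eps(T^{1-4c+\eps})$ zeros of $\xi^{(k)}$ up to height $T$ are simple and on the critical line.
\end{enumerate}
\end{corollary}

\begin{remark}
Our saddle point lies near the abscissa $\sigma=\frac12+2k/\log T$. There $T^{2-2\sigma}=e^{-4k}T$, which is the size allowed by the density hypothesis for the number $N(\sigma,T)$ of zeros of $\zeta$ to the right of $\sigma$. The estimate $N(\sigma,T)\ll T^{1-c(\sigma-1/2)}\log T$ is known for $c=\frac14$ \cite{Se} and for $c<1$ \cite{Ju}, and is stated for $c<\frac87$ in \cite{Co3}. At our abscissa these save at most $e^{-16k/7}$. This comparison plays no part in the proofs.

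We have not computed $C_\eps$, and we claim no numerical improvement for any particular small $k$.
\end{remark}

\subsection{Results for the local spacing}
The same exponent controls the heights at which $\Xi^{(k)}$ fails to resemble a cosine.

\begin{theorem}\label{thm:cosine}
Let $\eps,r>0$, $T\ge2$ and $0\le k\le\frac14\log T$. For all $t\in[T,2T]$ outside a set of measure $O_{\eps,r}(e^{-(4-\eps)k}T)$, there are $C_t>0$ and $B_t\in\R$ such that
\[
\Big|C_t\,\Xi^{(k)}\Big(t+\frac{2z}{\log T}\Big)-\cos(z+B_t)\Big|\le\eps\qquad\text{for all }z\in\C,\ |z|\le r.
\]
\end{theorem}

To measure how equal the gaps are, let $\gamma^-\le t<\gamma^+$ be the consecutive real zeros of $\Xi^{(k)}$ enclosing $t$, and put
\[
\Delta_k(t)=(\gamma^+-\gamma^-)\frac{\log T}{2\pi}.
\]

\begin{theorem}\label{thm:clt}
Let $T\to\infty$ and $k=k(T)\to\infty$ with $k=o(\log T)$. If $t$ is uniformly distributed in $[T,2T]$, then $\sqrt8\,k\,(\Delta_k(t)-1)$ converges in distribution to a standard Gaussian.
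\end{theorem}

\subsection{Outline of the proofs}
At height $T$, the factor $H(s+w/\ell)$ behaves like $H(s)e^w$. Hence $k$ differentiations multiply the term $H(s)n^{-s}$ of the approximate functional equation by about $\ell^k(1-x_n)^k$, where $x_n$ runs from $0$ to about $1$. We split this range at a small number $\theta$.

The terms below $\theta$ form a short Dirichlet polynomial $D$. By \eqref{eq:Appell}, the derivative $(HD)^{(k)}$ is an Appell polynomial evaluated at $z=1$. The corresponding function $R$ in \eqref{eq:saddle} is close to a short sum over primes, which is small at all but an exponentially small set of heights. So $R$ is close to the $R$-transform of a point mass at $0$, and the distinguished saddle point is close to $u=1$. The saddle point method then gives the size and the phase of $(HD)^{(k)}$.

The remaining terms are errors. After multiplication by a mollifier, a block with $x_n\approx x$ has a $2m$-th moment of polynomial size in $k$, with no power of $\log T$, as long as $mx<2$. Outside a set of relative measure about $e^{-4k}$, the block is therefore at most $e^{2k/m}\le e^{k\omega(x)}$. The damping $(1-x)^k$ compensates for this at every $x$, because convexity gives
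\begin{equation}\label{eq:key}
\log\frac1{1-x}=\int_0^x\frac{\dd y}{1-y}\ge\frac{x}{1-x/2}=\omega(x),\qquad 0\le x<1.
\end{equation}
This inequality is the source of the exponent $4$.

Finally, we follow the phase across the good heights and count sign changes of $\Xi^{(k)}$.

\section{Expanded background and related work}\label{sec:background}

\subsection{Zeros on the critical line}
Proposition~\ref{prop:Conrey} rests on Levinson's method \cite{Le}, which bounds a change of argument by a mollified second moment. We take from it both the mollifier and the detection of zeros through a change of argument. The difference is that we evaluate the argument pointwise outside an exceptional set, which allows a different moment for each part of the sum.

For small $k$ there has been major recent progress by pair correlation. Alp\"oge and Furman \cite{AF} obtain $\alpha_0>\frac23$ and $\alpha_1\ge0.858$; see also Lamzouri \cite{La}. Under the Riemann Hypothesis, the pair correlation of the zeros of $\xi'$ was studied in \cite{FGL}. These results do not address the rate at which $\alpha_k\to1$.

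\subsection{Repeated differentiation}
Berry \cite{Be} and Farmer and Rhoades \cite{FR} predicted that repeated differentiation drives many entire functions towards a cosine; see \cite{Fa} for a survey. A linearization around equally spaced zeros in \cite{FR} gives the rate $1/k$, which Theorem~\ref{thm:clt} confirms for $\Xi$. The last section of \cite{FR} turns to non-real zeros, and we believe that the expectation of an exponential rate in Proposition~\ref{prop:Conrey} goes back to that discussion.

Ki \cite{Ki} proved the cosine limit for $\Xi$, and Campbell, O'Rourke and Renfrew \cite{COR} proved it for a class of even functions with real zeros. Both results concern a neighborhood of the origin as $k\to\infty$. In Theorem~\ref{thm:cosine}, the height may be arbitrarily large compared with $k$.

Pemantle and Subramanian \cite{PS} used saddle points of Cauchy's integral to obtain equal spacing for a random function with Poisson zeros. Our Lemma~\ref{lem:saddle} is a local and quantitative variant of the Appell asymptotics in \cite{CJ}, and we follow that paper in using the ratio of consecutive Appell polynomials. The application to $\Xi$ in \cite{CJ} concerns the root distribution of its Appell and Jensen polynomials, and the zeros of $\xi^{(k)}$ are not considered there.

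\subsection{Dirichlet polynomials}
Raising a Dirichlet polynomial to the highest admissible power is a standard device in zero-density theory \cite{Mo}. Splitting a prime sum into ranges, each with its own moment, is familiar from work of Soundararajan \cite{So} and Harper \cite{Ha}. We use both devices through a random model.

Let $\chi$ be the random completely multiplicative function whose values $\chi(p)$ are independent and uniform on the unit circle. For a Dirichlet polynomial $P(s)=\sum a_nn^{-s}$ and an integer $q\ge2$, put
\[
\|P\|_q=\Big(\E\Big|\sum_na_n\chi(n)n^{-1/2}\Big|^q\Big)^{1/q}.
\]
The mean value theorem \cite[Theorem 6.1]{Mo} states that $\int_T^{2T}|\sum_{n\le N}b_nn^{-it}|^2\dd t=(T+O(N))\sum|b_n|^2$. Applied to $P^m$, it gives
\begin{equation}\label{eq:mvt}
\frac1T\int_T^{2T}|P(\tfrac12+it)|^{2m}\dd t\ll\|P\|_{2m}^{2m}\qquad\text{if $P$ is supported in $[0,2/m]$},
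\end{equation}
with an absolute constant.

We also use Hoeffding's bounds \cite{Ho}. If the $V_p$ are independent and centered with $|V_p|\le c_p$, then
\begin{equation}\label{eq:Hoeffding}
\E\,e^{q\sum V_p}\le e^{\frac12q^2\sum c_p^2}\quad(V_p\text{ real}),\qquad
\Big(\E\Big|\sum V_p\Big|^q\Big)^{1/q}\ll\Big(q\sum c_p^2\Big)^{1/2},
\end{equation}
again with an absolute constant. The last tool is the approximate functional equation.

\begin{lemma}[Theorem 4.13 in \cite{Ti}]\label{lem:afe}
For $s=\sigma+it$ with $\frac16\le\sigma\le\frac56$, and $X,Y\ge1$ with $2\pi XY=t$,
\[
\zeta(s)=\sum_{n\le X}n^{-s}+\frac{H(1-s)}{H(s)}\sum_{n\le Y}n^{s-1}+O\big(X^{-\sigma}\log t+t^{1/2-\sigma}Y^{\sigma-1}\big).
\]
\end{lemma}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}
We first state four intermediate results and deduce the theorem from them.

Let $\eps_0\le10^{-4}$ be a sufficiently small absolute constant. Fix $0<\eps\le\eps_0$, $0<\delta\le\eps^{10}$ and $r\ge10$, and put
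\[
\theta=\eps^3,\qquad\eta=\eps^5,\qquad\tau=\eps^7,\qquad\kappa=(1-4\eps)k.
\]
Unless stated otherwise, implied constants may depend on $\eps,\delta,r$ but not on $k$ or $T$, and
\begin{equation}\label{eq:range}
k_0\le k\le\ell/2=\tfrac14\log T,
\end{equation}
where $k_0=k_0(\eps,\delta,r)$ is a large integer. In particular $\ell$ is large. For $\sigma\ll1$ and $T/2\le t\le3T$, Stirling's formula gives
\begin{equation}\label{eq:Stirling}
\frac{H'}{H}(\sigma+it)=\frac12\log\frac t{2\pi}+\frac{i\pi}4+O\Big(\frac1T\Big)=\ell+O(1).
\end{equation}
Hence, for $s_0=\frac12+it$ with $t\in[T,2T]$,
\begin{equation}\label{eq:Hsize}
|H(s_0+w/\ell)|\asymp|H(s_0)|\,e^{\Re w}\qquad(|w|\le11\ell).
\end{equation}

Fix a test function $0\le\psi\le1$ with $\psi=1$ on $[0,1]$, and write $\psi_y(x)=\psi(x/y)$. Define a short piece of $\zeta$, a mollifier and a prime sum by
\[
D=\zeta[\psi_\theta],\qquad M=(1/\zeta)[\psi_\eta],\qquad Q(s)=\frac1\ell\sum_{x_n\le\theta}\Lambda(n)n^{-s}.
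\]
Our main term is $F=(HD)^{(k)}$. With $f_s(w)=e^{-w}(HD)(s+w/\ell)$, formula \eqref{eq:Appell} becomes
\begin{equation}\label{eq:FAppell}
F(s)=\ell^kA_{k,f_s}(1),\qquad F'(s)=\ell^{k+1}A_{k+1,f_s}(1).
\end{equation}
The first result evaluates such Appell polynomials.

\begin{lemma}\label{lem:saddle}
Let $k$ be large in terms of $\eps$ alone. Let $f$ be holomorphic on $|w|\le2k$ and suppose that
\begin{enumerate}
\item[(S1)] $f(w)\ne0$ and $|f'(w)/f(w)|\le\delta$ for $|w-k|\le\eps k$,
\item[(S2)] $|f(w)|\le e^{\eps^2k/200}|f(k)|$ for $|w|\le2k$.
\end{enumerate}
Then $A_{k,f}(1)=f(k)e^{L(f)}$, where $|L(f)|\le1+\delta k$ and $L(f)$ depends continuously on $f$ in the uniform norm. Moreover, with an absolute implied constant,
\begin{equation}\label{eq:ratio}
\frac{A_{k+1,f}(1)}{A_{k,f}(1)}=1+\frac{f'(k)}{f(k)}+O\Big(\frac\delta\eps\big(\delta+k^{-1/2}\big)+k^{-2}\Big).
\end{equation}
\end{lemma}

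The second result contains the arithmetic. Let
\[
\Omega=\{w\in\C:\ (1-2\eps)k\le\Re w\le4k/\tau,\ |\Im w|\le k\}.
\]

\begin{proposition}\label{prop:good}
There are an integer $b\ll1$ and a set $\cB\subset[T,2T]$ of measure $|\cB|\ll e^{-(4-17\eps)k}T$ with the following properties. Let $t\in[T,2T]\setminus\cB$, $s_0=\frac12+it$ and $M_t=|M(s_0+k/\ell)|$.
\begin{enumerate}
\item At every point $s_0+w/\ell$ with $w\in\Omega$,
\[
|Q|\le\frac\delta2,\qquad|DM-1|\le\frac12,\qquad\Big|\frac{D'}{\ell D}+Q\Big|\le e^{-\tau\Re w}.
\]
\item For every test function $g$ supported in $[0,\frac32]$,
\[
M_t\,|\zeta[g](s_0)|\ll\max_{j\le b}\ \sup_{0\le x\le3/2}|g^{(j)}(x)|\,e^{\kappa\omega(x+3\eta)}.
\]
\end{enumerate}
\end{proposition}

We call the heights $t\in[T,2T]\setminus\cB$ \emph{good}. Near them, $F$ describes $\xi^{(k)}$.

\begin{proposition}\label{prop:asymp}
Let $t$ be good, $s_0=\frac12+it$ and $|s-s_0|\le r/\ell$. Then $f_s$ satisfies \textup{(S1)} and \textup{(S2)}, we have $F(s)\neq0$, and
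\begin{gather}
\Big|\frac{F'(s)}{\ell F(s)}-1\Big|\le2\delta,\label{eq:speed}\\
\xi^{(k)}(s)=F(s)+(-1)^k\overline{F(1-\bar s)}+O\big(e^{-\tau k}|F(s_0)|\big).\label{eq:twoterms}
\end{gather}
\end{proposition}

By \eqref{eq:speed}, $|F(s)|\asymp|F(s_0)|$ in this disk. Let $\varphi(t)$ denote an argument of $i^kF(\frac12+it)$. For real $t$ within $r/\ell$ of a good height, \eqref{eq:twoterms} then gives
\begin{equation}\label{eq:phase}
\Xi^{(k)}(t)=2|F(\tfrac12+it)|\big(\cos\varphi(t)+O(e^{-\tau k})\big).
\end{equation}

The last ingredient is the total number of zeros. For fixed $k$ it is found in \cite{Co1}. We prove a uniform version in Appendix~\ref{app}.

\begin{lemma}\label{lem:count}
For all $k\ge0$ and $T\ge2$, with an absolute implied constant,
\[
N_k(T)=\frac T{2\pi}\log\frac T{2\pi e}+O\big((k+\log T)\log T\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\delta=\eps^{10}$ and $r=10$. For $k<k_0$ the claim follows from Lemma~\ref{lem:count}, so assume \eqref{eq:range}. Let $Z_k(T)$ be the number of distinct real zeros of $\Xi^{(k)}$ in $(T,2T]$. We first show that
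\begin{equation}\label{eq:Zk}
Z_k(T)\ge\frac1{2\pi}\int_T^{2T}\log\frac t{2\pi}\dd t-O\big(e^{-(4-18\eps)k}T\log T\big).
\end{equation}

Cut $[T,2T]$ into closed intervals of equal length between $1/(2\ell)$ and $1/\ell$. Let $\cG$ be the union of those which contain a good height. Then $[T,2T]\setminus\cG\subset\cB$, and $\cG$ has at most $1+2\ell|\cB|$ components.

On a component $[t_1,t_2]$, choose $\varphi$ continuously. By \eqref{eq:phase}, $\Xi^{(k)}$ has sign $(-1)^n$ wherever $\varphi=n\pi$. So it has at least $(\varphi(t_2)-\varphi(t_1))/\pi-2$ distinct zeros in $(t_1,t_2)$.

By \eqref{eq:FAppell} and Lemma~\ref{lem:saddle}, for $s=\frac12+it$ with $t\in[t_1,t_2]$,
\[
F(s)=\ell^ke^{-k}(HD)(s+k/\ell)\,e^{L(f_s)},
\]
where $L(f_s)\ll k$ is continuous in $t$. Hence, up to $O(k)$, the increment of $\varphi$ is the change of $\arg(HD)$ along the left side of the rectangle
\[
\tfrac12+k/\ell\le\Re s\le\sigma_1:=\tfrac12+4k/(\tau\ell),\qquad t_1\le\Im s\le t_2.
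\]
By Proposition~\ref{prop:good}(1) and \eqref{eq:Stirling}, $HD$ has no zeros in this rectangle and its logarithmic derivative is $O(\ell)$ there. The horizontal sides therefore contribute $O(k)$. On the right side, $D'/D=-\ell Q+O(\ell e^{-4k})$. Since $1/T\le e^{-4k}$, we obtain
\[
\varphi(t_2)-\varphi(t_1)=\int_{t_1}^{t_2}\Big(\frac12\log\frac t{2\pi}-\ell\Re Q(\sigma_1+it)+O(\ell e^{-4k})\Big)\dd t+O(k).
\]
Summing over the components and completing the range of integration gives
\begin{align*}
\pi Z_k(T)\ge{}&\frac12\int_T^{2T}\log\frac t{2\pi}\dd t-\ell\,\Big|\int_T^{2T}Q(\sigma_1+it)\dd t\Big|-\ell\int_{\cB}|Q(\sigma_1+it)|\dd t\\
&-O\big(\ell e^{-4k}T+k+k\ell|\cB|\big).
\end{align*}
Termwise integration bounds the second term by $O(T^\theta)$. For the third, apply H\"older's inequality with exponent $2\lfloor2/\theta\rfloor\ge1/\theta$, then \eqref{eq:mvt} and the moment bound \eqref{eq:Qnorm} below. The result is $O(\ell T(|\cB|/T)^{1-\theta})$. Now $(4-17\eps)(1-\theta)\ge4-18\eps$, and $e^{-(4-18\eps)k}T\ge T^{4\eps}$ by \eqref{eq:range}. This proves \eqref{eq:Zk}.

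A multiple zero of order $m$ satisfies $m\le2(m-1)$. Hence, for any $U$,
\[
E_k(2U)-E_k(U)\le2\big(N_k(2U)-N_k(U)-Z_k(U)\big).
\]
For $U\ge e^{4k_0}$, put $j=\min(k,\lfloor\frac14\log U\rfloor)$. Rolle's theorem gives $Z_k(U)\ge Z_j(U)-k$, and \eqref{eq:Zk} applies to $Z_j(U)$. With Lemma~\ref{lem:count} we find
\[
E_k(2U)-E_k(U)\ll\big(e^{-(4-18\eps)k}U+U^{5\eps}+k\big)\log U.
\]
Sum this over those $U=T/2,T/4,\dots$ which are at least $e^{4k_0}$. The remaining zeros lie below height $2e^{4k_0}$, so there are $O(k)$ of them. Thus
\[
E_k(T)\ll\big(e^{-(4-18\eps)k}T+T^{5\eps}\big)\log T\ll e^{-(4-20\eps)k}\,T\log T.
\]
As $\eps$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\subsection{The proof of Lemma \ref{lem:saddle}}
In this proof all implied constants are absolute. Let $R$ be as in \eqref{eq:saddle}. By (S1), $|R(v)|\le\delta$ for $|v-1|\le\eps$. By Cauchy's estimate, $|R'(v)|\le2\delta/\eps$ for $|v-1|\le\eps/2$.

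At $z=1$, the saddle point equation reads $u-1=uR(u)$. By Rouch\'e's theorem it has exactly one solution $u$ with $|u-1|<\eps$. This solution satisfies $|u-1|\le2\delta$ and depends continuously on $f$.

Integrate \eqref{eq:Appell} over the circle $w=kue^{i\vartheta}$. For $d\in\{0,1\}$ this gives
\begin{equation}\label{eq:KV}
A_{k+d,f}(1)=f(ku)\,e^{k(u-1)}u^{-k-d}\int_{-\pi}^{\pi}K_d(\vartheta)V(\vartheta)\dd\vartheta,
\end{equation}
where
\[
K_d(\vartheta)=\frac{(k+d)!}{2\pi k^{k+d}}\exp\big(ke^{i\vartheta}-i(k+d)\vartheta\big),\qquad
V(\vartheta)=\frac{f(kue^{i\vartheta})}{f(ku)}\exp\big(k(u-1)(e^{i\vartheta}-1)\big).
\]
The kernels satisfy
\[
\int_{-\pi}^\pi K_d\dd\vartheta=1,\qquad|K_0|\ll\sqrt k\,e^{-k\vartheta^2/5},\qquad|K_1-K_0|\le(|\vartheta|+1/k)|K_0|.
\]

For $|\vartheta|\le\eps/4$, the saddle point equation shows that
\[
V(\vartheta)=\exp\Big(-k\int_u^{ue^{i\vartheta}}\big(R(v)-R(u)\big)\dd v\Big).
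\]
The exponent has modulus at most $2k\delta\vartheta^2/\eps$, so $|V-1|\le2k\delta\eps^{-1}\vartheta^2e^{k\vartheta^2/10}$.

For $\eps/4\le|\vartheta|\le\pi$, we use (S2) and $|f(k)/f(ku)|\le e^{2\delta^2k}$ to get
\[
|V|\le\exp\big(\eps^2k/200+2\delta^2k+4\delta k\big)\le e^{\eps^2k/160}\le e^{k\vartheta^2/10}.
\]
This range contributes $O(\sqrt k\,e^{-\eps^2k/160})=O(k^{-2})$ to $\int|K_0||V-1|$. Combining the two ranges,
\begin{align*}
\int K_0V\dd\vartheta&=1+O\big(\delta/\eps+k^{-2}\big),\\
\int(K_1-K_0)V\dd\vartheta&=\int(K_1-K_0)(V-1)\dd\vartheta\ll\frac{\delta}{\eps\sqrt k}+k^{-2}.
\end{align*}
The first integral lies within $\frac12$ of $1$. By \eqref{eq:KV} we may therefore take, with principal logarithms,
\[
L(f)=-k\int_1^uR(v)\dd v+k(u-1-\log u)+\log\int K_0V\dd\vartheta.
\]
This is continuous in $f$, and its modulus is at most $6\delta^2k+1\le\delta k+1$. Finally, $1/u=1-R(u)=1-R(1)+O(\delta^2/\eps)$. Dividing the two cases of \eqref{eq:KV} gives \eqref{eq:ratio}.\qed

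\subsection{The proof of Proposition \ref{prop:good}}
Let $g$ be a test function and $b\ge2$. Extend $g$ to $x<0$ by its Taylor polynomial of degree $b$ at $0$, multiplied by a fixed cutoff. Fourier inversion of this extension gives
\begin{equation}\label{eq:Fourier}
g(x)=\int_\R\hat g(v)e^{-ivx}\dd v\quad(x\ge0),\qquad|\hat g(v)|\ll_b|g|_b(1+|v|)^{-b}.
\end{equation}
The sequence $\chi(n)e^{-ivx_n}$ has the same law as $\chi(n)$. So Minkowski's inequality yields, for every Dirichlet polynomial $P$,
\begin{equation}\label{eq:multiplier}
\|P[g]\|_q\ll|g|_2\,\|P\|_q.
\end{equation}

Since $k$ may stay fixed while $T\to\infty$, we cannot afford any power of $\log T$. The next lemma shows that the mollifier removes them.

\begin{lemma}\label{lem:mollify}
Let $q\ge2$ and $b=32q+2$. For all test functions $g$ and $h$,
\[
\big\|\zeta[g]\cdot(1/\zeta)[h]\big\|_q\ll_q|g|_b\,|h|_b.
\]
\end{lemma}

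\begin{proof}
Let $\zeta_\chi(v)=\prod_{p\le T}(1-\chi(p)p^{-1/2}e^{-ivx_p})^{-1}$. Test functions vanish at $x_n$ for $n>T$. Hence, by \eqref{eq:Fourier}, the random variable to be estimated equals
\[
\iint\hat g(v)\hat h(v')\frac{\zeta_\chi(v)}{\zeta_\chi(v')}\dd v\dd v'.
\]
Put $a=|v-v'|$. Then $\log|\zeta_\chi(v)/\zeta_\chi(v')|=\sum_{p\le T}V_p$, where the $V_p$ are independent and centered. The function $\log|1-z|$ is $4$-Lipschitz on $|z|\le2^{-1/2}$, so $|V_p|\le4p^{-1/2}\min(2,ax_p)$. Splitting at $x_p=1/(2+a)$ and using Mertens' estimates gives
\[
\sum_{p\le T}\frac{\min(4,a^2x_p^2)}p\le4\log(2+a)+O(1).
\]
By \eqref{eq:Hoeffding}, the $L^q$ norm of $\zeta_\chi(v)/\zeta_\chi(v')$ is thus $O_q((2+a)^{32q})$. The lemma follows from Minkowski's inequality and \eqref{eq:Fourier}.
\end{proof}

Let $P$ be a Dirichlet series and $B$ a Dirichlet polynomial, both allowed to depend on $k$ and $T$. We call the pair $(P,B)$ \emph{tame} if for each $q$ there is a $b$, independent of $k$ and $T$, such that
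\[
\|B\cdot P[g]\|_q\ll_qk^b|g|_b\qquad\text{for all test functions }g.
\]
For a tame pair, a single exceptional set serves all test functions at once.

\begin{lemma}\label{lem:large}
Let $(P,B)$ be tame, with $B$ supported in $[0,\lambda]$ where $\lambda\in\{0,2\eta\}$. There are $b\ll1$ and a subset of $[T,2T]$ of measure $\ll k^{O(1)}e^{-4\kappa}T$ such that, for all other $t\in[T,2T]$ and all test functions $g$ supported in $[0,\frac32]$,
\[
\big|(B\cdot P[g])(\tfrac12+it)\big|\ll\max_{j\le b}\ \sup_{0\le x\le3/2}|g^{(j)}(x)|\,e^{\kappa\omega(x+\lambda+\tau)}.
\]
\end{lemma}

\begin{proof}
Fix $0<y\le\frac32+\tau$, and let $m\ge1$ be the largest integer with $m(y+\lambda)<2$. Then $(m+1)(y+\lambda)\ge2$, which is equivalent to $2/m\le\omega(y+\lambda)$.

Choose a test function $g_0$ which equals $1$ on $[0,y]$ and vanishes on $[2/m-\lambda,\infty)$. If $g$ is supported in $[0,y]$, then $g=g_0g$, and \eqref{eq:Fourier} gives
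\[
\big|(B\cdot P[g])(\tfrac12+it)\big|\ll|g|_b\,\mathcal M(t),\qquad
\mathcal M(t)=\int_\R\big|(B\cdot P[g_0e^{-ivx}])(\tfrac12+it)\big|\frac{\dd v}{(1+|v|)^b}.
\]
The function $\mathcal M$ does not depend on $g$, and the polynomials in its definition are supported in $[0,2/m]$. Let $b_0$ be the tameness exponent for $q=2m$, and take $b\ge b_0+2$. Minkowski's inequality and \eqref{eq:mvt} give
\[
\Big(\frac1T\int_T^{2T}\mathcal M(t)^{2m}\dd t\Big)^{1/2m}\ll k^{b_0}\int_\R(1+|v|)^{b_0-b}\dd v\ll k^{b_0}.
\]
By Markov's inequality, $\mathcal M(t)\le e^{2\kappa/m}$ outside a set of measure $\ll k^{2mb_0}e^{-4\kappa}T$. Outside that set,
\begin{equation}\label{eq:oneblock}
\big|(B\cdot P[g])(\tfrac12+it)\big|\ll|g|_b\,e^{\kappa\omega(y+\lambda)}\qquad\text{for all $g$ supported in $[0,y]$}.
\end{equation}

Now fix finitely many test functions $\rho_i$ which sum to $1$ on $[0,\frac32]$, with $\rho_i$ supported in $[y_i-\tau,y_i]$ and $0<y_i\le\frac32+\tau$. Discard the exceptional sets of all the $y_i$, take the largest $b$, and apply \eqref{eq:oneblock} to each $g\rho_i$. On the support of $\rho_i$ we have $y_i\le x+\tau$. Since $\omega$ is increasing, the lemma follows.
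\end{proof}

We next bound the prime sum.

\begin{lemma}\label{lem:primes}
For $q\ge2$ and $\Re w\ge0$,
\begin{equation}\label{eq:Qnorm}
\|Q(\cdot+w/\ell)\|_q\ll_q1.
\end{equation}
Moreover, $\sup_{w\in\Omega}|Q(\frac12+it+w/\ell)|\le\delta/2$ for all $t\in[T,2T]$ outside a set of measure $\ll k^2e^{-4\kappa}T$.
\end{lemma}

\begin{proof}
For $j\ge0$, let $y_j=(1-\eps)^j\theta$, and let $Q_j$ be the part of $Q$ with $y_{j+1}<x_n\le y_j$. In the random model for $Q_j(\cdot+w/\ell)$, group together the powers of each prime. This gives independent centered variables, indexed by the primes with $x_p\le y_j$ and bounded by $4x_pp^{-1/2}e^{-y_{j+1}\Re w}$. Since $\sum_{x_p\le y}x_p^2/p\ll y^2$, the second bound in \eqref{eq:Hoeffding} gives
\[
\|Q_j(\cdot+w/\ell)\|_q\le C\sqrt q\,y_j\,e^{-y_{j+1}\Re w}
\]
with an absolute constant $C$. Summing over $j$ proves \eqref{eq:Qnorm}.

Put $m_j=\lfloor2/y_j\rfloor$. Then $\sqrt{2m_j}\,y_j\le2\sqrt{y_j}$. If $w$ is within distance $1$ of $\Omega$, then
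\[
2m_jy_{j+1}\Re w\ge2(2-\theta)(1-\eps)\big((1-2\eps)k-1\big)\ge4\kappa.
\]
The function $|Q_j(\frac12+it+w/\ell)|^{2m_j}$ is subharmonic in $w$. Its supremum over $\Omega$ is therefore at most its integral over the $1$-neighborhood of $\Omega$, which has area $O(k^2)$. By \eqref{eq:mvt}, uniformly in $j$,
\[
\frac1T\int_T^{2T}\sup_{w\in\Omega}|Q_j(\tfrac12+it+w/\ell)|^{2m_j}\dd t\ll k^2\big(2C\sqrt{y_j}\big)^{2m_j}e^{-4\kappa}.
\]
Define $c=c(\eps,\delta)$ by $c\sum_jy_j^{1/4}=\delta/2$. By Markov's inequality, the set of $t$ for which $\sup_\Omega|Q_j|>cy_j^{1/4}$ for some $j$ has measure
\[
\ll k^2e^{-4\kappa}T\sum_{j\ge0}\big(2Cy_j^{1/4}/c\big)^{2m_j}.
\]
The series converges, and its sum depends only on $\eps$ and $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
We have $M(\cdot+k/\ell)=(1/\zeta)[\psi_\eta e^{-kx}]$ and $|\psi_\eta e^{-kx}|_b\ll k^b$. So the pair $(\zeta,M(\cdot+k/\ell))$ is tame by Lemma~\ref{lem:mollify}. Lemma~\ref{lem:large} with $\lambda=2\eta$ gives (2), because $\tau\le\eta$. The bound on $Q$ in (1) is Lemma~\ref{lem:primes}.

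For the other two bounds, consider
\[
P_1=DM-1,\qquad P_2=(D'/\ell+QD)M.
\]
By M\"obius inversion, the coefficients of $P_1$ vanish for $x_n\le\eta$. By the identity $\sum_{d\mid n}\Lambda(d)=\log n$, those of $P_2$ vanish for $x_n\le\theta$. Both polynomials are therefore supported in $[\eta,4\theta]$.

Since $D'/\ell=\zeta[-x\psi_\theta]$, Lemma~\ref{lem:mollify} and \eqref{eq:Qnorm} give
\[
\|P_1\|_q\ll_q1,\qquad\|P_2\|_q\le\|D'M/\ell\|_q+\|Q\|_{2q}\|DM\|_{2q}\ll_q1.
\]
By \eqref{eq:multiplier}, the pairs $(P_1,1)$ and $(P_2,1)$ are tame.

Fix a test function $\rho$ supported in $[\eta/2,5\theta]$ and equal to $1$ on $[\eta,4\theta]$. Then $P_i(s_0+w/\ell)=P_i[\rho e^{-wx}](s_0)$. For $x\in[\eta/2,5\theta]$ and $w\in\Omega$,
\[
\kappa\,\omega(x+\tau)\le(1+\eps)\kappa x\le(1-3\eps)kx\le(1-\eps)\,x\Re w.
\]
Outside the exceptional sets of Lemma~\ref{lem:large} with $\lambda=0$, it follows that
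\[
|P_i(s_0+w/\ell)|\ll k^be^{-\eps\eta\Re w/2}\qquad(w\in\Omega).
\]
As $\eps\eta/2>\tau$ and $k\ge k_0$, the left side is at most $\frac12e^{-\tau\Re w}$. Since $D'/(\ell D)+Q=P_2/(1+P_1)$, this proves (1).

The union $\cB$ of the four exceptional sets has measure $\ll k^{O(1)}e^{-(4-16\eps)k}T\ll e^{-(4-17\eps)k}T$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:asymp}}
Write $s=s_0+z/\ell$ with $|z|\le r$. By Proposition~\ref{prop:good}(1) we have $M_t\ne0$, and we put $\mathcal N=|H(s_0)|/M_t$.

\smallskip\noindent\emph{The main term.}
If $|w-k|\le\eps k$, then $z+w\in\Omega$. Proposition~\ref{prop:good}(1) and \eqref{eq:Stirling} show that $f_s(w)\neq0$ and
\begin{equation}\label{eq:RisQ}
-\frac{f_s'(w)}{f_s(w)}=Q(s+w/\ell)+O\big(1/\ell+e^{-\tau k/2}\big).
\end{equation}
This gives (S1). The same bounds give $|D(s+k/\ell)|\asymp|D(s_0+k/\ell)|\asymp1/M_t$, so $|f_s(k)|\asymp\mathcal N$ by \eqref{eq:Hsize}.

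For $|w|\le2k$, apply Proposition~\ref{prop:good}(2) to $g=\psi_\theta e^{-(z+w)x}$, which is supported in $[0,2\theta]$. As $|z+w|\le3k$, this yields
\[
|f_s(w)|\asymp|H(s_0)|\,|\zeta[g](s_0)|\ll\mathcal Nk^be^{6\theta k+k\omega(2\theta+3\eta)}\le\mathcal Nk^be^{9\theta k}.
\]
Since $9\theta<\eps^2/200$, condition (S2) holds for $k\ge k_0$. Lemma~\ref{lem:saddle} and \eqref{eq:FAppell} now give $F(s)\ne0$, the bound \eqref{eq:speed}, and
\begin{equation}\label{eq:Flower}
|F(s_0)|\gg\ell^k\mathcal Ne^{-\delta k}.
\end{equation}

\smallskip\noindent\emph{The functional equation.}
Let $s'=\sigma+it'$ satisfy $|s'-s_0|\le\frac13$, and let $|a|\le\frac1{25}$. Apply Lemma~\ref{lem:afe} at $s'$ with
\[
X=e^{a\ell}\sqrt{t'/2\pi},\qquad Y=e^{-a\ell}\sqrt{t'/2\pi}.
\]
The error is $O(T^{-\sigma/2+1/50}\log T)$. Replacing $t'$ by $t$ in $X$ and $Y$ changes each sum by at most one term. These terms are absorbed in the error, because $|H(1-s')/H(s')|\asymp T^{1/2-\sigma}$.

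Multiply by $H(s')$, whose modulus is $\asymp T^{\sigma/2-1/4}|H(s_0)|$. Then average over $a$ against a fixed smooth even probability density supported in $[-\frac1{25},\frac1{25}]$. By evenness both sums receive the same weight $\Psi$, and we obtain
\[
\xi(s')=\Phi(s')+\Phi(1-s')+O\big(T^{-1/5}|H(s_0)|\big),\qquad\Phi=H\cdot\zeta[\Psi].
\]
The real test function $\Psi$ depends on $t$ but not on $s'$, and $|\Psi|_b\ll1$. Since $\log\sqrt{t/2\pi}=\ell+O(1)$, it equals $1$ on $[0,0.95]$ and vanishes on $[1.05,\infty)$.

The error term is holomorphic in $s'$, so we may apply Cauchy's estimate on the circle of radius $\frac14$ about $s$. By \eqref{eq:range} we have $k!\,4^k\ll\sqrt k\,(2\ell/e)^k\ll\ell^k$ and $T\ge e^{4k}$. Trivially $M_t\le T^\eta$. Therefore
\begin{equation}\label{eq:afek}
\xi^{(k)}(s)=\Phi^{(k)}(s)+(-1)^k\overline{\Phi^{(k)}(1-\bar s)}+O\big(\ell^k\mathcal Ne^{-k/2}\big).
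\end{equation}

\smallskip\noindent\emph{The long terms.}
Differentiating term by term gives
\[
\Phi^{(k)}(s)-F(s)=\ell^kH(s_0)\,\zeta[(\Psi-\psi_\theta)W](s_0),
\]
where
\[
W(x)=\frac{k!}{2\pi i}\oint\frac{H(s+w/\ell)}{H(s_0)}\,e^{-(z+w)x}\frac{\dd w}{w^{k+1}}.
\]
The function $\Psi-\psi_\theta$ is supported in $[\theta,1.05]$. On this interval $\nu(x):=\max(1-x,\frac1{20})\ge|1-x|$. Differentiate $j\le b$ times in $x$, and then take the contour $|w|=k/\nu(x)\le10\ell$. By \eqref{eq:Hsize},
\[
|W^{(j)}(x)|\ll k^j\,k!\,e^k\big(\nu(x)/k\big)^k\ll k^{j+1}\nu(x)^k.
\]
Proposition~\ref{prop:good}(2) now gives
\[
|\Phi^{(k)}(s)-F(s)|\ll\ell^k\mathcal Nk^{b+1}\sup_{\theta\le x\le1.05}\nu(x)^ke^{\kappa\omega(x+3\eta)}.
\]

For $\theta\le x\le0.95$ we have $3\eta\le3\eps^2x$, so $\omega(x+3\eta)\le(1+\eps)\omega(x)$. By \eqref{eq:key},
\[
\nu(x)^ke^{\kappa\omega(x+3\eta)}\le e^{-k\omega(x)+(1-3\eps)k\omega(x)}\le e^{-3\eps\theta k}.
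\]
For $0.95\le x\le1.05$ we have $\omega(x+3\eta)<2.3$ and $\log20>2.9$, so the same expression is at most $e^{-k/2}$. Hence
\[
\Phi^{(k)}(s)=F(s)+O\big(\ell^k\mathcal Ne^{-2\eps\theta k}\big).
\]
This also holds at $1-\bar s=s_0-\bar z/\ell$. Insert both estimates into \eqref{eq:afek} and compare with \eqref{eq:Flower}. Since $2\eps\theta-\delta>\tau$, we obtain \eqref{eq:twoterms}.\qed

\section{Proofs of the local spacing results}\label{sec:spacing}

\subsection{Proof of Theorem \ref{thm:cosine}}
Let $t$ be good and $s_0=\frac12+it$. Integrating \eqref{eq:speed} gives, for $|z|\le r$,
\[
F(s_0+iz/\ell)=F(s_0)e^{iz+h(z)},\qquad|h(z)|\le2\delta r.
\]
For $s=s_0+iz/\ell$ we have $1-\bar s=s_0+i\bar z/\ell$ and $\Xi^{(k)}(t+z/\ell)=i^k\xi^{(k)}(s)$. Thus \eqref{eq:twoterms} gives
\begin{equation}\label{eq:cosine}
\Big|\frac{\Xi^{(k)}(t+z/\ell)}{2|F(s_0)|}-\cos\big(z+\varphi(t)\big)\Big|\le e^r\big(e^{2\delta r}-1\big)+O(e^{-\tau k}).
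\end{equation}
The right side can be made as small as we wish by choosing first $\delta$ and then $k_0$. The heights which are not good have measure $O(e^{-(4-17\eps)k}T)$, and $\eps$ is arbitrarily small. This proves the theorem for $k\ge k_0$. For $k<k_0$, the exceptional set may be all of $[T,2T]$.\qed

\subsection{Proof of Theorem \ref{thm:clt}}
Take $\eps=\eps_0$ and $r=10$. Choose $\delta$ so small that the right side of \eqref{eq:cosine} is below $\frac1{100}$ for large $k$. Put $Q_t=Q(\frac12+it+k/\ell)$. We first show that, with probability tending to $1$,
\begin{equation}\label{eq:gap}
\Delta_k(t)=1+\Re Q_t+o(1/k).
\end{equation}

For $\Re w\ge k/2$ we have
\[
\|Q(\cdot+w/\ell)\|_2^2\le\ell^{-2}\sum_n\Lambda(n)(\log n)\,n^{-1-k/\ell}\ll k^{-2}.
\]
By \eqref{eq:mvt} and subharmonicity on disks of radius $k/4$, the mean square of $\sup_{w\in\Omega}|Q(\frac12+it+w/\ell)|$ is $O(k^{-2})$. So, with probability tending to $1$, the height $t$ is good and this supremum is at most $k^{-2/3}$.

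Fix such a $t$ and let $|s-s_0|\le10/\ell$. By \eqref{eq:RisQ}, Lemma~\ref{lem:saddle} applies to $f_s$ with $2k^{-2/3}$ in place of $\delta$. By Cauchy's estimate, $Q(s+k/\ell)=Q_t+O(k^{-5/3})$. Hence \eqref{eq:ratio} gives
\[
\frac{F'(s)}{\ell F(s)}=1-Q_t+O\big(k^{-7/6}+1/\ell\big)=1-Q_t+o(1/k).
\]
It follows that $\varphi'=\ell(1-\Re Q_t+o(1/k))$ within $10/\ell$ of $t$.

In the range $|z|\le9$, \eqref{eq:cosine} and Rouch\'e's theorem give exactly one zero of $\Xi^{(k)}(t+z/\ell)$ within $\frac1{20}$ of each zero of the cosine. These zeros are real by symmetry, and \eqref{eq:cosine} excludes real zeros farther from those of the cosine. So $|\ell(\gamma^+-\gamma^-)-\pi|\le\frac1{10}$, and $\varphi(\gamma^+)-\varphi(\gamma^-)$ lies within $\frac12$ of $\pi$. By \eqref{eq:phase}, this difference also lies within $O(e^{-\tau k})$ of a multiple of $\pi$. Consequently
\[
\ell(\gamma^+-\gamma^-)\big(1-\Re Q_t+o(1/k)\big)=\pi+O(e^{-\tau k}).
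\]
Since $|Q_t|^2\le k^{-4/3}$, this is \eqref{eq:gap}.

It remains to find the law of $kQ_t$, which we do by Selberg's method of moments \cite{Se}. Let
\[
S(t)=\sum_{x_p\le k^{-1/2}}c_p\,p^{-it},\qquad c_p=kx_pe^{-kx_p}p^{-1/2}.
\]
By \eqref{eq:mvt}, the mean square of $kQ_t-S(t)$ is $O(k^2/\ell^2+k^2e^{-2\sqrt k})=o(1)$. The two terms come from the higher prime powers and from the larger primes. We have $\max c_p\ll k/\ell\to0$. Partial summation with Mertens' estimate $\sum_{x_p\le x}x_p/p=x+O(1/\ell)$ gives
\[
\sum c_p^2=\int_0^{k^{-1/2}}k^2xe^{-2kx}\dd x+O(k/\ell)\longrightarrow\frac14.
\]
By Lindeberg's theorem, $\Re\sum c_p\chi(p)$ converges in law to a centered Gaussian of variance $\frac18$. Its moments converge as well, since they are bounded by \eqref{eq:Hoeffding}.

Every fixed power of $S$ has length $T^{o(1)}$ and coefficients of size $T^{o(1)}$. The off-diagonal terms in the average of $S^j\bar S^{j'}$ over $[T,2T]$ therefore contribute $T^{-1+o(1)}$, and the diagonal terms equal the corresponding moment of $\sum c_p\chi(p)$. So $\Re S(t)$, and with it $k\Re Q_t$, has the same Gaussian limit. The theorem follows from \eqref{eq:gap}.\qed

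\appendix
\section{Counting the zeros of $\xi^{(k)}$}\label{app}
\begin{proof}[Proof of Lemma \ref{lem:count}]
The function $\xi^{(k)}(\frac12+w)$ is even or odd, and has order one. After removing a power of $w$, it is an entire function of $w^2$ of order $\frac12$. Hence it has infinitely many zeros, and its Hadamard product in $w^2$ has no exponential factor. Writing $\beta+i\gamma$ for the zeros of $\xi^{(k)}$, we get
\[
\Re\frac{\xi^{(k+1)}}{\xi^{(k)}}(\sigma+it)=\sum_{\beta+i\gamma}\frac{\sigma-\beta}{(\sigma-\beta)^2+(t-\gamma)^2}.
\]
By induction on $k$, all zeros satisfy $0\le\beta\le1$, and this sum is positive for $\sigma>1$.

Let $\Theta_k(t)$ be the continuous change of $\arg\xi^{(k)}$ from $2$ to $2+it$. Then
\begin{equation}\label{eq:Theta}
\Theta_k(t)=\sum_{\beta+i\gamma}\int_0^t\frac{2-\beta}{(2-\beta)^2+(v-\gamma)^2}\dd v.
\end{equation}
On the line $\sigma=2$, each ratio $\xi^{(j+1)}/\xi^{(j)}$ stays in the right half-plane, and it is real at $s=2$. So $|\Theta_k-\Theta_0|\le k\pi/2$. Stirling's formula then gives, for all real $t$,
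\[
\Theta_k(t)=\frac t2\log\frac{|t|}{2\pi e}+O(k+1).
\]
A zero with $\gamma\in[t,t+1]$ contributes at least $\frac25$ to $\Theta_k(t+1)-\Theta_k(t)$. There are therefore $O(k+\log(|t|+2))$ such zeros.

Now take $t=T$ in \eqref{eq:Theta}. A zero with $|\gamma|\le2T$ contributes
\[
\pi\,\mathbf 1_{0<\gamma\le T}+O\Big(\frac1{1+|\gamma|}+\frac1{1+|T-\gamma|}\Big),
\]
and a zero with $|\gamma|>2T$ contributes $O(T/\gamma^2)$. Summing the errors over unit intervals gives $\Theta_k(T)=\pi N_k(T)+O((k+\log T)\log T)$, as required.
\end{proof}

\end{document}
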